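# Factorization and entropy at large central charge

Claude

*Autonomous unpublished manuscript*

## Abstract

El-Showk and Papadodimas argued that correlators can factorize only when the central charge $c$ is large, and suggested that a large $c$ in turn forces a large entropy density. We prove the converse of the first statement for the stress tensor, and a quantitative form of the second. In every unitary conformal field theory in $d\ge4$ obeying standard axioms and the averaged null energy condition, the normalized stress tensor is a generalized free field up to errors of order $c^{-\theta}$. The coefficient of the entropy density obeys $\tilde c\ge\kappa\,c^{\alpha}$ at large $c$. The positive constants $\theta,\alpha,\kappa$ depend only on $d$. We assume no large $N$ expansion and no sparseness of the spectrum.

## 1. Introduction

A conformal field theory with a semiclassical AdS dual has a large central charge $c$, light operators whose correlators factorize, and a large entropy at high temperature. El-Showk and Papadodimas [1] studied how these properties depend on one another. They observed that stress tensor exchange obstructs factorization unless $c\to\infty$. Writing the entropy density as $\tilde c/\beta^{d-1}$, they also proposed that $c\to\infty$ implies $\tilde c\to\infty$, and stated that their argument for this was not a proof.

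In this paper we ask the following question:

*How much of this structure follows from a large central charge alone?*

We find that for $d\geq4$:

i) On states of bounded energy the stress tensor is never parametrically larger than $\sqrt c$.

ii) All of its correlators factorize as $c\to\infty$, at a rate that is uniform over theories.

iii) The entropy coefficient $\tilde c$ grows at least as a power of $c$.

Factorization is usually an input to the study of holography [1,2]. Positivity of energy flux is known to bound the three-point functions $\langle TTT\rangle$ and $\langle TT\mathcal O\rangle$ in terms of $c$ [3,4]. Belin et al. [5] recently proposed a universal large $c$ behavior for higher-point stress tensor correlators, and left a rigorous proof open. On the thermal side, $\tilde c/c$ has been computed in free and holographic theories [6], and sharp *upper* bounds on $\tilde c$ have recently been conjectured [7,8]. We know of no earlier proof of ii), or of any general lower bound on $\tilde c$ that diverges with $c$ for $d>2$.

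The basic idea is simple. The modes of $T_{\mu\nu}$ with spacelike momentum are superpositions of positive light-ray operators. They are therefore bounded by the energy, independently of $c$, and they disappear from $T/\sqrt c$ as $c\to\infty$. By a theorem of Robinson and Greenberg [9], a field without such modes is a generalized free field. Most of the work goes into showing that the limit exists and making the argument quantitative. The entropy then comes from filling small cells of space with the resulting gravitons.

The plan of the paper is as follows. Section 2 gives the assumptions and results, and Section 3 collects some general consistency requirements. Sections 4, 5 and 6 prove i), ii) and iii). Section 7 discusses what remains open, and two appendices contain technical proofs.

## 2. Main picture: consequences of a large central charge

### 2.1 Setting

We take $d\ge4$ and signature $(+,-,\dots,-)$. Let $\Pi_E$ project onto $P^0\le E$. Let $H=\frac12(P^0+K^0)$ be the Hamiltonian on the unit sphere, and put $\Lambda=1+H$. We write $O_R$ for the double cone of radius $R$ at the origin, and $\langle\cdot\rangle$ for the expectation value in the vacuum $\Omega$. Our assumptions are the following.

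**(A1)** The conformal group acts unitarily, with positive energy and a unique vacuum. There is a covariant net of von Neumann algebras $\mathfrak A(O)$ which commute at spacelike separation and for which $\Omega$ is cyclic. The theory extends to the cylinder $\mathbb R\times S^{d-1}$ [10].

**(A2)** There is a local, Hermitian, conserved, symmetric and traceless primary $T_{\mu\nu}$ of dimension $d$. Its two-point function is $c$ times a fixed structure. For real $f$ supported in $O$, the closure of $T(f)$ is affiliated with $\mathfrak A(O)$.

**(A3)** $T$ obeys a polynomial energy bound in the sense of Fredenhagen and Hertel [11]. In particular
$$A=\max_{\mu\nu}\|\Pi_1T_{\mu\nu}(0)\Pi_1\|<\infty .$$
Nothing is assumed about the size of $A$.

**(A4)** $T$ integrates to the conformal generators, and it obeys the averaged null energy condition (ANEC) [12]. Thus $\int ds\,T_{nn}(x+sn)\ge0$ for null $n$, and the integral of this operator over a null plane normal to $n$ is $n\cdot P$.

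The symbols $\lesssim$ and $O(\cdot)$ involve constants that never depend on the theory. The letter $K$ denotes such a constant, and $\|f\|_r$ is a Schwartz norm of such an order $r$. Both $K$ and $r$ may increase from line to line.

### 2.2 Results

**Theorem 1.** For all $E>0$,
$$\|\Pi_ET_{\mu\nu}(x)\Pi_E\|\lesssim(1+\sqrt c)\,E^d .$$

**Theorem 2.** Let $c\ge1$ and $\tau=T/\sqrt c$. There is $\theta>0$, depending only on $d$, such that
$$\big\|\big([\tau(f),\tau(g)]-\langle[\tau(f),\tau(g)]\rangle\big)\Lambda^{-K}\big\|\lesssim c^{-\theta}\|f\|_r\|g\|_r .\tag{2.1}$$
Moreover, for every $n$,
$$\Big|\langle\tau(f_1)\cdots\tau(f_n)\rangle-\sum_{\rm pairings}\ \prod_{(i<j)}\langle\tau(f_i)\tau(f_j)\rangle\Big|\le K_n\,c^{-\theta}\prod_i\|f_i\|_{r_n}.\tag{2.2}$$

**Theorem 3.** Let $Z(\beta)=\mathrm{Tr}\,e^{-\beta H}$. There are $\alpha,c_0,\beta_0>0$, depending only on $d$, such that for $c\ge c_0$ and $\beta\le\beta_0$,
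$$\log Z(\beta)\gtrsim\beta^{-(d-1)}\min\big(\beta^{-1},c^\alpha\big).\tag{2.3}$$
Consequently
$$\tilde c\equiv\liminf_{\beta\to0}\frac{d\,\beta^{d-1}\log Z(\beta)}{\mathrm{Vol}(S^{d-1})}\ \gtrsim\ c^\alpha .$$

### 2.3 Some comments

1. Theorem 1 has the optimal dependence on $E$, and on $c$ for $c\geq1$, as one sees by acting on the vacuum.

2. The Ward identity fixes a nonzero part of $\langle\tau\tau\tau\rangle$ at order $c^{-1/2}$. So along a sequence of theories the stress tensor factorizes *if and only if* $c\to\infty$. Other operators need not factorize.

3. The bound (2.3) has two regimes. For $\beta^{-1}\le c^\alpha$ it shows the $(d+1)$-dimensional growth of a gas in AdS. At higher temperatures it is extensive, with a coefficient that diverges with $c$.

4. Fermionic or charged sectors only increase $Z$, so it is enough to consider the vacuum sector of the bosonic observables.

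## 3. Consistency requirements for the stress tensor

### 3.1 Energy bounds and truncation

Scale invariance gives $\|\Pi_ET(x)\Pi_E\|\le AE^d$. The block of $T(f)$ between unit energy windows at $m$ and $n$ involves only frequencies of $f$ near $m-n$. Its norm is therefore at most $A(1+m+n)^d$ times a rapidly decreasing function of $m-n$. The Schur test gives, for integers $s\ge0$,
$$\|(1+P^0)^s\,T(f)\,(1+P^0)^{-s-d}\|\le K_sA\|f\|_{r_s}.\tag{3.1}$$

Every conformal generator $G$ obeys $\pm G\lesssim H$, and is a sum of terms that shift $H$ by $0$ or $\pm1$. A product of $k$ generators is thus bounded by $\Lambda^k$. Since $[H,T(f)]$ is again a smeared stress tensor, (3.1) also holds with $\Lambda$ in place of $1+P^0$. By a partition of unity, this version extends to test functions on the cylinder. We call a vector smooth if it lies in the domain of every $\Lambda^k$.

We will need bounded versions of $Q=T(f)$, with $f$ real and supported in $O$. Let $F_R$ be the spectral projection of $|Q|=(Q^*Q)^{1/2}$ onto $(R,\infty)$. Let $Q^{[R]}$ be the Hermitian part of $Q(1-F_R)$. Both operators lie in $\mathfrak A(O)$, and $\|Q^{[R]}\|\le R$. For a unit vector $\psi$ in the domain of all powers of $P^0$ we have $(Q-Q^{[R]})\psi=\frac12(QF_R+F_RQ)\psi$. The spectral theorem then gives
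$$\|Q^{[R]}\psi\|\le\|Q\psi\|,\qquad \|(Q-Q^{[R]})\psi\|\le\frac{\|Q^2\psi\|}R,\qquad|\langle\psi|Q-Q^{[R]}|\psi\rangle|\le\frac{\|Q\psi\|^2}R,\tag{3.2}$$
$$\|F_R\psi\|\le\frac{\|Q\psi\|}R,\qquad\|Q\psi\|^2\le R^2+\|F_R\psi\|\,\|Q^2\psi\|.\tag{3.3}$$

### 3.2 Modes with spacelike momentum

**Lemma 1.** Fix a compact set $\mathcal K$ of spacelike momenta. If $\hat f$ is supported in $\lambda\mathcal K$, then
$$|\langle\psi'|T(f)|\psi\rangle|\lesssim(\lambda+\lambda^{-1})^K\|f\|_r\,\|(P^0)^{1/2}\psi'\|\,\|(P^0)^{1/2}\psi\| .$$

*Proof.* By scaling take $\lambda=1$. We may also take $f$ real. Conservation and tracelessness allow us to replace $\hat f(p)$ by its transverse traceless part.

For spacelike $p$, the space $p^\perp$ is Lorentzian. The transverse traceless tensors are therefore spanned by $n\otimes n$, where $n=(1,\vec n)$ is null and $n\cdot p=0$. Fix a Euclidean inner product on tensors. The map
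$$h\mapsto\int d\vec n\,\delta(n\cdot p)\,(n\otimes n,h)\,n\otimes n$$
is positive definite on the transverse traceless tensors and smooth in $p$. Inverting it, we obtain
$$T(f)=\int d\vec n\int d^dx\,\varphi_n(x)\,T_{nn}(x).$$
Here $\varphi_n$ is constant along $n$ and rapidly decreasing in the other directions, with bounds controlled by $\|f\|_r$. In a smooth state the integral converges absolutely, because $\langle\psi|T|\psi\rangle$ is a smooth tensor on the cylinder.

On each null plane $n\cdot x=u$, the ANEC bounds the integral by $\sup|\varphi_n|$ times $n\cdot P\le2P^0$. Integrating over $u$ and $\vec n$ gives $\pm T(f)\lesssim\|f\|_rP^0$. The claim follows by polarization and density. ∎

### 3.3 The antipodal map

Let $\iota$ be the map $(t,\vec n)\mapsto(t+\pi,-\vec n)$ of the cylinder.

**Lemma 2.** For $f$ supported in a fixed bounded time interval,
$$|\langle\psi'|T(\iota f)-(-1)^dT(f)|\psi\rangle|\lesssim\|f\|_r\,\|H^{1/2}\psi'\|\,\|H^{1/2}\psi\| .$$

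*Proof.* Parametrize a null geodesic by the time $t$, with tangent $k=(1,\vec e)$. A segment of length $\pi$ is a complete null line in some Poincaré patch, whose Weyl factor along the segment is a sine. The ANEC therefore reads (compare [13])
$$\mathcal E(t)=\int_0^\pi ds\,\sin^d\!s\;T_{kk}(t+s)\ \ge0 .$$

Integrate this over the initial position and direction at fixed $t$. The geodesic flow preserves the measure, and the average of $T_{kk}$ over directions is $\frac d{d-1}T_{00}$. The result is thus a fixed multiple of $H$. It follows that $\mathcal E$, smeared with any bounded function of compact support, is bounded by a multiple of $H$.

The function $\sin^d s$ vanishes to order $d$ at both endpoints and is annihilated by $\prod_{j=0}^d(\partial_s+i(d-2j))$. Hence, with $\partial_t$ the derivative along the geodesic,
$$\prod_{j=0}^d\big(\partial_t+i(d-2j)\big)\,\mathcal E(t)=d!\,\big[T_{kk}(t+\pi)-(-1)^dT_{kk}(t)\big].$$
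Flowing for a time $\pi$ is the action of $\iota$. Modulo its trace, any test tensor is a smooth superposition of the tensors $k\otimes k$. Smearing the identity and integrating by parts proves the lemma. ∎

A related identity connects $\iota$ with the square of the light transform [14].

### 3.4 States of low energy

Fix a real Schwartz function $\chi$ on $\mathbb R^{d-1}$ whose Fourier transform equals 1 on the unit ball. For an operator $B$, define the spatial average
$$B_\ell=\int d^{d-1}x\,\chi(\vec x)\,B(\ell\vec x).$$
The next lemma says that local observables cannot distinguish states of low energy from the vacuum. Statements of this kind appear in [15,16]. We need a version that is uniform over theories.

**Lemma 3.** For $B\in\mathfrak A(O_1)$ and $\ell\ge1$,
$$\|\Pi_E(B_\ell-\langle B\rangle)\Pi_E\|\lesssim(E+\sqrt E)\,\ell^{-1/3}\|B\| .\tag{3.4}$$
Consequently, for $B\in\mathfrak A(O_\rho)$ and $E\rho\le1$,
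$$\|\Pi_E(B-\langle B\rangle)\Pi_E\|\lesssim\sqrt{E\rho}\,\|B\|.\tag{3.5}$$

*Proof.* Take $B$ Hermitian and of norm 1. Smear it over spacetime translations of size $\delta\le1$. This changes $\Pi_EB\Pi_E$ by $O(\delta E)$, and makes $[P_\mu,B]$ a local operator of norm $O(1/\delta)$.

Let $G=P^0\pm P^i\ge0$, and let $Y$ be bounded and Hermitian with $[G,Y]$ bounded. Expanding $e^{-i\lambda Y}Ge^{i\lambda Y}\ge0$ to second order and optimizing over $\lambda$ gives
$$|\langle\psi|[G,Y]|\psi\rangle|^2\le2\langle\psi|G|\psi\rangle\,\|[Y,[G,Y]]\| .$$

Apply this to $Y_i=\int d^{d-1}x\,x^i\chi(\vec x)B(\ell\vec x)$. By locality, only points with $|\vec x-\vec x'|\lesssim1/\ell$ contribute to the double commutator, so its norm is $O(\delta^{-1}\ell^{1-d})$. Now $\partial_\ell B_\ell$ is, up to a phase, $\sum_i[P^i,Y_i]$. For a unit vector in the range of $\Pi_E$ we obtain
$$|\partial_\ell\langle\psi|B_\ell|\psi\rangle|\lesssim(E/\delta)^{1/2}\,\ell^{-(d-1)/2}.$$
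This is integrable for $d\ge4$, and $B_\ell\to\langle B\rangle$ weakly by clustering. Integrating from $\ell$ to infinity and choosing $\delta=\ell^{-1/3}$ proves (3.4).

For (3.5), rescale to $\rho=1$, take $\ell=1$, and use $\|\Pi_E(B-B_1)\Pi_E\|\lesssim E$. ∎

### 3.5 Local commutators with causal momenta

The last ingredient is the distributional core of the Robinson–Greenberg theorem [9]. We need it without reference to a vacuum, and we prove it in Appendix A.

**Lemma 4.** Let $\mathcal B(x,y)$ be a tempered distribution that vanishes for spacelike $x-y$. Suppose that its Fourier transform vanishes wherever either momentum $p$ or $q$ is spacelike. Then the Fourier transform is supported on $p+q=0$.

## 4. The size of the stress tensor

We now prove Theorem 1, which amounts to $A\lesssim1+\sqrt c$. If this fails, there is a sequence of theories along which $A/(1+\sqrt c)\to\infty$. Put $\phi=T/A$. We will show that $\phi$ has central commutators in the limit, and hence Gaussian fluctuations at short distances. These will contradict Lemma 3.

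By (3.1), polynomials in smeared $\phi$'s and in bounded functions of $P^0$ obey energy bounds that are uniform along the sequence. For such an operator, write $X\approx0$ if $\|\Pi_EX\Pi_E\|\to0$ for every $E$. The uniform bounds imply that then $\|X\Pi_E\|\to0$, and that operators with $X\approx0$ form a two-sided ideal.

### 4.1 Commutators become central

Choose unit vectors $\psi,\psi'$ in the range of $\Pi_E$ in each theory. The distributions $\langle\psi'|[\phi(x),\phi(y)]|\psi\rangle$ are uniformly bounded, so a subsequence converges.

The limit is local. Since $A\to\infty$, Lemma 1 shows that it vanishes at spacelike momenta. Lemma 4 then says that its dependence on a common translation of $x$ and $y$ is polynomial. After smearing, this dependence is also bounded, because translations preserve $\Pi_E$. It is therefore constant.

The vectors and the subsequence were arbitrary. So $C=[\phi(f),\phi(g)]$ satisfies $C(x)\approx C$ for every translation $x$. Two things follow:
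$$[C,w(P^0)]\approx0\quad\text{for Schwartz }w,\qquad\quad[C,\phi(h)]\approx0 .\tag{4.1}$$
The first comes from averaging over time translations. For the second, take compactly supported test functions and translate $C$ until it is spacelike to $h$. The general case follows by continuity.

### 4.2 A contradiction at short distances

After passing to a subsequence, a fixed component of $\phi$ has $\|\Pi_1\phi(0)\Pi_1\|=1$. Smear this component with $\rho^{-d}g(x/\rho)$, where $g$ is real, is supported in $O_1$ and has integral 1. Call the result $Q$. We hold $\rho$ small and fixed. In this subsection the constants implied by $\lesssim$ do not depend on $\rho$.

The function $m(E)=\|Q\Pi_E\|$ is nondecreasing. On $[1,2]$ it lies between $1/2$ and a $\rho$-dependent constant. The lower bound holds because $\Pi_1Q\Pi_1=\Pi_1\phi(0)\Pi_1+O(\rho)$. By the pigeonhole principle, along a further subsequence there are fixed $1\le E<E'\le2$ with $m(E')\le2m(E)$. Write $m=m(E)$.

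Use a fixed smooth partition of frequencies to write $Q=a+a^\dagger$, where $a$ raises the energy by at most 1. Only a fixed band of frequencies contributes to $a\Pi_3$, so
$$\|a\Pi_3\|\lesssim1$$
uniformly in $\rho$. Put $X=[a,a^\dagger]$. By (4.1), $(1-\Pi_{E'})X\Pi_E\approx0$. Hence
$$\|X\Pi_E\|\le\max\big(\|a\Pi_{E'}\|^2,\|a^\dagger\Pi_{E'}\|^2\big)+o(1)\lesssim m^2 .$$

We have $Q^2=a^{\dagger2}+2a^\dagger a+a^2+X$. Since $X$ is asymptotically central,
$$a^2a^{\dagger2}\approx a^{\dagger2}a^2+4a^\dagger aX+2X^2,\qquad(a^\dagger a)^2\approx a^{\dagger2}a^2+a^\dagger aX .$$
Taking expectation values in the range of $\Pi_E$ gives
$$\|Q^2\Pi_E\|\lesssim m^2 .\tag{4.2}$$

Now let $F\in\mathfrak A(O_\rho)$ be the projection onto $|Q|>1/4$. The vacuum norm $\|Q\Omega\|^2$ is proportional to $c/A^2\to0$, so $\langle F\rangle\to0$ by (3.3). Lemma 3 then gives $\|F\Pi_E\|^2\lesssim\sqrt\rho+o(1)$. Inserting this and (4.2) into (3.3), we find
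$$m^2\le\tfrac1{16}+K\rho^{1/4}m^2+o(1).$$
For small $\rho$ this contradicts $m\ge1/2$. Theorem 1 is proved. ∎

## 5. Emergence of a generalized free field

From now on $c\ge1$ and $\epsilon=c^{-1/2}$. By Theorem 1, the field $\tau=\epsilon T$ obeys (3.1) with a universal constant.

Fix smooth vectors with $\|\Lambda^K\psi\|,\|\Lambda^K\psi'\|\le1$, for a sufficiently large $K$, and consider any component of
$$\mathcal B(x,y)=\langle\psi'|[\tau(x),\tau(y)]|\psi\rangle .$$
We use the kernel theorem to pass between product test functions and general test functions $F(x,y)$. In Sections 5.1 and 5.2, $O(\epsilon)$ includes a factor of a Schwartz norm of the test function.

### 5.1 An approximate Huygens principle

Suppose that $x$ lies in the timelike future of $y$, in the same Poincaré patch. Their time separation $t$ and angular distance $\vartheta$ on the cylinder obey $\vartheta<t<2\pi-\vartheta$. Hence $\iota^{-1}x$ is spacelike to $y$. By Lemma 2 and locality, $\mathcal B=O(\epsilon)$ in this region. The same holds in the past, with $\iota$ in place of $\iota^{-1}$.

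The order of $\mathcal B$ is universally bounded. For a large fixed $L$ we may therefore split $((x-y)^2)^LF$ into its future, past and spacelike parts, each of which is differentiable enough to be a test function. This gives
$$\mathcal B\big(((x-y)^2)^LF\big)=O(\epsilon).$$
The exact version of this statement is familiar from globally conformal invariant theories [17].

Write $\mathcal B[u,h]$ for the value of $\mathcal B$ on the test function with Fourier transform $u(p)\,h(p+q)$. We have two estimates.

**(a)** $\mathcal B[\Box^Lv,h]=O(\epsilon)$, where $\Box$ is the wave operator in $p$.

**(b)** $\mathcal B[u,h]=O(\epsilon(\lambda+\lambda^{-1})^K)$ if, on the support of the test function, $p\in\lambda\mathcal K$ throughout or $q\in\lambda\mathcal K$ throughout. This is Lemma 1.

### 5.2 The commutator carries almost no momentum

Let $D_+$ and $D_-$ be the fundamental solutions of $\Box^L$ supported in the past and future cones respectively. Put $D=D_+-D_-$. For a large fixed $M$, define the finite-dimensional space
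$$\mathcal N=\mathrm{span}\{\partial^\gamma D:\ |\gamma|<M\}.$$
It consists of solutions of $\Box^LN=0$, and it is invariant under Lorentz transformations and dilations.

*Step 1. If $u$ is annihilated by $\mathcal N$, then $\mathcal B[u,h]=O(\epsilon)$.*

The solutions $v_\pm=D_\pm*u$ of $\Box^Lv_\pm=u$ decrease rapidly, with all derivatives, in the regions $\pm p^0\ge-|\vec p|/2$. By hypothesis $z=v_+-v_-=D*u$ vanishes to order $M$ at the origin.

Let $\zeta$ be homogeneous of degree zero and smooth away from the origin. Take it equal to 1 for $p^0\ge|\vec p|/2$ and to 0 for $p^0\le-|\vec p|/2$. Then $v=v_-+\zeta z$ is rapidly decreasing and of class $C^{M-1}$, and
$$u=\Box^Lv-\Box^L(\zeta z).$$

The first term is controlled by (a). The second is rapidly decreasing, is supported in $|p^0|\le|\vec p|/2$, and vanishes to order $M-2L$ at the origin. Decompose it into dyadic shells and apply (b). For large $M$ the sum converges, which proves Step 1.

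*Step 2. For $P\ne0$, no nonzero element of $\mathcal N$ vanishes on $\mathcal U=\{p:(P-p)^2<0\}$.*

The open set $\mathcal U$ contains a nonzero null vector, since we can make $P\cdot p$ large with $p$ null. It also contains the nearby timelike and spacelike vectors.

Suppose $N\in\mathcal N$ vanishes on $\mathcal U$. Matrix elements of a finite-dimensional representation are analytic. So $N$ vanishes on the whole orbit of $\mathcal U$ under the connected group of Lorentz transformations and dilations. This orbit contains one of the half-spaces $\pm p^0>0$. Uniqueness for the hyperbolic equation $\Box^LN=0$ gives $N=0$.

*Step 3.* Choose a homogeneous basis $N_i$ of $\mathcal N$. By Step 2 there are dual test functions $u_i$ with compact support in $\mathcal U$. By Step 1,
$$\mathcal B[u,h]=\sum_iN_i(u)\,\mathcal B[u_i,h]+O(\epsilon).$$
If $h$ is supported close to $P$, then $q$ ranges over a compact spacelike set in each term on the right. So (b) gives $\mathcal B[u,h]=O(\epsilon)$.

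For $h$ supported close to $\lambda P$ we use $u_i(p/\lambda)$ instead, which costs only powers of $\lambda$. Cover the Euclidean unit sphere by finitely many such neighborhoods, and sum over dyadic $\lambda\gtrsim1/\ell$. We conclude that $\mathcal B(F)=O(\epsilon\ell^K)$ whenever $\hat F$ vanishes for $|p+q|<1/\ell$.

In particular, let $C=[\tau(f),\tau(g)]$ with $f,g$ real and $\|f\|_r=\|g\|_r=1$. For the spatial average of Section 3.4 we obtain
$$|\langle\psi'|C-C_\ell|\psi\rangle|\lesssim\epsilon\,\ell^K .\tag{5.1}$$

### 5.3 The commutator is almost a number

Cut $f$ and $g$ off smoothly so that they are supported in $O_R$. Truncate the two resulting operators at level $R$, and let $B$ be the commutator of the truncations. Then $B\in\mathfrak A(O_R)$ and $\|B\|\le2R^2$. By (3.1) and (3.2),
$$\|(1+P^0)^{-2d}(C-B)(1+P^0)^{-2d}\|\lesssim1/R .$$
This estimate is translation invariant, so it also holds for $C_\ell-B_\ell$.

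Lemma 3, rescaled by $R$, gives
$$\|\Pi_E(B_\ell-\langle B\rangle)\Pi_E\|\lesssim R^3(1+E)(\ell/R)^{-1/3}.$$
Take $\ell=R^{13}$, so that the right side is $(1+E)/R$. Summing over dyadic energies and using (5.1), we get
$$|\langle\psi'|C-\langle C\rangle|\psi\rangle|\lesssim R^{-1}+\epsilon R^{K}.$$
Choosing $R$ to be a small power of $c$ makes this $O(c^{-2\theta})$ for some $\theta>0$.

Finally, apply the estimate with $\psi'$ proportional to $(C-\langle C\rangle)\psi$, whose $\Lambda^K$ norm is controlled by (3.1). This proves (2.1).

### 5.4 Factorization

Write $f_1=f^-+f'$, where $f^-$ is obtained by a smooth frequency cutoff. The cutoff equals 1 for energy transfer below $-2/\ell$ and 0 for energy transfer above $-1/\ell$. Then $\tau(f^-)\Omega=0$ and $\|f^-\|_r\lesssim\ell^K\|f_1\|_r$. The two-point function gives $\|\tau(f')^\dagger\Omega\|\lesssim\ell^{-d}\|f_1\|_r$.

Commute $\tau(f^-)$ to the right through the $n$-point function, using (2.1) and (3.1). The result is the Wick recursion
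$$\langle\tau(f_1)\cdots\tau(f_n)\rangle=\sum_{i\ge2}\langle\tau(f_1)\tau(f_i)\rangle\,\Big\langle\prod_{j\ne1,i}\tau(f_j)\Big\rangle+O\big(\ell^{-d}+c^{-\theta}\ell^K\big),$$
where the exponent $K$ does not depend on $n$. Choose $\ell$ to be a small power of $c$ and decrease $\theta$. Induction on $n$ gives (2.2), and completes the proof of Theorem 2. ∎

## 6. The CFT at finite temperature

### 6.1 Gravitons in a single cell

The spectral density of $\tau$ fills the interior of the light cone. A unit region therefore supports about $\nu^d$ modes of frequency $\nu$, whereas an ordinary free field has only $\nu^{d-1}$. By Theorem 2, each mode can store a fixed amount of information. The following statement is proved in Appendix B.

**Proposition 5.** There are $\alpha,\nu_0>0$ with the following property. For $\nu_0\le\nu\le c^\alpha$ there are an integer $N\asymp\nu^d$, unitaries $U_s\in\mathfrak A(O_{3/4})$ labeled by $s\in\{\pm1\}^N$, and Hermitian operators $B_1,\dots,B_N\in\mathfrak A(O_1)$ with $\|B_k\|\lesssim1$. The $U_s$ have bounded commutators with the conformal generators. Averaging over uniformly random $s$,
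$$\mathbb E\,\langle U_s^\dagger HU_s\rangle\lesssim N\nu,\qquad\quad\mathbb E\,s_k\langle U_s^\dagger B_kU_s\rangle\ge1 .$$

### 6.2 Large central charge requires many degrees of freedom

A dilation by $\ell\le1$ maps $O_1$ to a diamond over a spherical cap of angular radius $2\arctan\ell$. Using rotations, place $M\asymp\ell^{1-d}$ mutually spacelike copies of this diamond on the sphere. Apply an independent copy of $U_s$ in each of them. Let $\hat\rho$ be the mixture of the resulting $2^{MN}$ pure states.

*Energy.* For the unitary $U$ in any one cell, $U^\dagger[H,U]$ is localized in that cell. It commutes with the other unitaries, so the energies of the cells add. Undoing the dilation turns $H$ into $\frac12(P^0/\ell+\ell K^0)\le H/\ell$. Hence
$$\mathrm{Tr}\,\hat\rho H\le K_1MN\nu/\ell .$$

*Entropy.* Let $\hat\rho_\pm$ be the mixtures conditioned on one of the $MN$ signs. The corresponding $B_k$ commutes with the unitaries of the other cells. Proposition 5 therefore gives $\|\hat\rho_+-\hat\rho_-\|_1\gtrsim1$. By Pinsker's inequality, the mutual information between this sign and the quantum system $\mathsf Q$ is at least $\frac18\|\hat\rho_+-\hat\rho_-\|_1^2\ge\kappa_1$, for a universal $\kappa_1>0$.

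The signs are independent and the states are pure. As in the bound on random access codes [18], the chain rule and strong subadditivity give
$$S(\hat\rho)=I(s;\mathsf Q)=\sum_iI(s_i;\mathsf Q,s_1,\dots,s_{i-1})\ge\sum_iI(s_i;\mathsf Q)\ge\kappa_1MN .$$

The Gibbs variational principle now yields
$$\log Z(\beta)\ge S(\hat\rho)-\beta\,\mathrm{Tr}\,\hat\rho H\ge MN\big(\kappa_1-K_1\beta\nu/\ell\big).$$
Choose
$$\nu=\min\Big(c^\alpha,\frac{\kappa_1}{2K_1\beta}\Big),\qquad\ell=\frac{2K_1\beta\nu}{\kappa_1}\le1 .$$
For large $c$ and small $\beta$ we have $\nu\ge\nu_0$. Then $\log Z\gtrsim\ell^{1-d}\nu^d\asymp\nu\,\beta^{-(d-1)}$, which is Theorem 3. ∎

## 7. Discussions

For $d\ge4$, a large central charge by itself produces a sector of almost free gravitons, and this sector is enough to force $\tilde c\to\infty$. Combined with the argument of [1], this shows that factorization of any operator above the free-field bound requires a divergent entropy density.

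Several things are not proved here.

First, we have not computed $\theta$ and $\alpha$, and the proofs would give small values. The prefactors are not explicit, since Theorem 1 rests on a compactness argument. In particular, we have not shown that connected correlators of $T$ are $O(c)$, as they are in large $N$ theories.

Second, the linear bound $\tilde c\gtrsim c$ contemplated in [1] remains open. Free fields show that $\alpha\le1$. Heuristically, the gas in one cell has energy $\nu^{d+1}$ and collapses when this reaches $c$. We therefore do not expect a construction based on gravitons to go beyond $\alpha=1/(d+1)$. A linear bound would have to detect the black hole microstates themselves.

Finally, we have not treated $d=3$. The integral in Lemma 3 then diverges logarithmically, and (A3) fails for the free scalar. Lemmas 1, 2 and 4 still apply, and it would be interesting to repeat the analysis using energy bounds on the sphere.

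## Appendix A. Proof of Lemma 4

Fix $P\ne0$. Choose two non-parallel null vectors $n,n'$, and a ball around $P$ on which $n\cdot P'>1$ and $n'\cdot P'>1$. Let $\hat h$ be supported in this ball, and define
$$b(\xi)=\int d^dy\,h(y)\,\mathcal B(y+\xi,y).$$
It suffices to show that $b=0$. We know that $b$ vanishes at spacelike $\xi$. Its momentum support consists of causal $p$ such that $P'-p$ is also causal for some $P'$ in the ball.

On the slab $0<n\cdot p<1$, both $p$ and $P'-p$ must lie in the same half of the light cone as $n$. This confines $p$ to a bounded set. Let $a(s)$ be a Schwartz function whose Fourier multiplier is compactly supported in $0<n\cdot p<1$. Then
$$w(\xi)=\int ds\,a(s)\,b(\xi+sn)$$
has compact momentum support, and is real analytic.

Choose a spacelike $\xi_0$ with $n\cdot\xi_0=0$. For $|\xi-\xi_0|<\delta$, the interval $(\xi+sn)^2=\xi^2+2s\,n\cdot\xi$ is negative unless $|s|\gtrsim1/\delta$. Since $a$ decreases rapidly and $b$ is tempered, testing $w$ against any bump rescaled to size $\delta$ around $\xi_0$ gives $O(\delta^\infty)$. All Taylor coefficients of $w$ vanish, so $w=0$. Thus $\hat b$ vanishes on the slab.

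Next write $\xi=\eta+sn$, with $\eta$ in a complementary hyperplane. Smear $b$ over a small set of $\eta$ on which $n\cdot\eta\ne0$. The result is a distribution in $s$ supported on a half-line. Its Fourier transform is the boundary value of a holomorphic function and vanishes on an interval, so it is zero.

Hence $b$ is supported on causal vectors orthogonal to $n$, that is, on the line $\mathbb Rn$. The same argument applies to $n'$, so $b$ is supported at the origin. Then $\hat b$ is a polynomial that vanishes on a slab, and $b=0$. ∎

## Appendix B. Proof of Proposition 5

The natural candidates for $U_s$ are displacement operators. We truncate them, because we do not know in advance that exponentials of $T(f)$ create states of finite energy.

We take $R=\nu^{b}$, rounded up to an integer. The exponent $b$ is chosen large, then $\alpha$ small, then $\nu_0$ large. The exponents $K$ below do not depend on $b$ or $\alpha$.

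### B.1 Wave packets

The spectral density of $\tau$ is supported in the forward cone and is bounded by $K|p|^d$. The density $W(p)$ of the component $\tau_{12}$ is homogeneous of degree $d$. It is smooth and positive on a small closed ball $\mathcal V$ around $(1,\vec0)$.

Fix a real $w\in C_c^\infty(O_{1/2})$ with $\int|\hat w|^2=1$. For each of the $N\asymp\nu^d$ points $k\in\mathbb Z^d\cap\nu\mathcal V$, define
$$a_k^\dagger=W(k)^{-1/2}\,\tau_{12}\big(w\,e^{-ik\cdot x}\big).$$
The rapid decrease of $\hat w$ gives
$$\langle a_ka_k^\dagger\rangle=1+o(1),\qquad|\langle a_ka_l^\dagger\rangle|\lesssim(1+|k-l|)^{-d-1},\qquad\|a_k\Omega\|=O(\nu^{-\infty}).$$

Set
$$a=\sum_ks_ka_k,\qquad Q=a+a^\dagger,\qquad Y_k=i(a_k^\dagger-a_k),\qquad\mu_k=i\langle[Y_k,Q]\rangle .$$
Then $\mu_k=2\sum_ls_l\,\mathrm{Re}\langle a_ka_l^\dagger\rangle+o(1)$. Also $[H,a_k^\dagger]$ involves one more derivative of the test function. It follows that
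$$|\mu_k|\lesssim1,\qquad\mathbb E\,s_k\mu_k=2+o(1),\qquad\mathbb E\langle QHQ\rangle\lesssim N\nu .\tag{B.1}$$

### B.2 A sublinear energy bound

We adapt an argument of Buchholz [19]. Let $\Theta_n$ project onto $H<n$, with $\Theta_0=0$.

The generator $\partial_t$ of cylinder time is timelike, so $\partial_t(k\cdot x)\gtrsim\nu$ on the support of $w$. Non-stationary phase and (3.1) give
$$\|(1-\Theta_{n-1})\,a\,\Theta_n\|\le O(\nu^{-\infty})\,n^d .$$
For $n\le R^2$ this is at most 1. In the same range, Theorem 2 gives $\|[a,a^\dagger]\Theta_n\|\lesssim N$ once $\alpha$ is small enough. Therefore
$$\|a\Theta_n\|^2\le\|a^\dagger\Theta_{n-1}\|^2+1\le\|a\Theta_{n-1}\|^2+KN .$$

By induction, $\|Q\Theta_n\|\lesssim\sqrt{Nn}$ for $n\le R^2$. By (3.2), the truncation $Q^{[R]}$ obeys the same bound. It does so also for $n>R^2$, because its norm is at most $R$. A dyadic sum gives
$$\|Q^{[R]}\Lambda^{-3/4}\|\lesssim\sqrt N .\tag{B.2}$$

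### B.3 The unitaries

Average $Q^{[R]}$ and $Q$ over conformal transformations within a distance $\nu^{-K_0}$ of the identity, using a smooth probability density. Call the results $V$ and $Q'$. The operator $Q'$ is again a smeared $\tau$. We fix $K_0$ so large that (B.1) continues to hold with $Q'$ in place of $Q$, and we now define $\mu_k$ using $Q'$.

The operator $V$ is bounded, Hermitian and localized in $O_{3/4}$. Commutators with conformal generators act on the averaging density, so each costs only a power of $\nu$. From (B.2), (3.2) and (3.1),
$$\|(\mathrm{ad}_H^jV)\Lambda^{-3/4}\|\lesssim\nu^{K_j},\qquad\|\Lambda^j(V-Q')\Lambda^{-j-2d}\|\lesssim\nu^{K_j}/R .\tag{B.3}$$

Put $U_s=e^{iV}$ and $\psi_\lambda=e^{i\lambda V}\Omega$ for $0\le\lambda\le1$. These vectors are smooth. The first estimate in (B.3) implies
$$\frac d{d\lambda}\|\Lambda^j\psi_\lambda\|\le\|[\Lambda^j,V]\psi_\lambda\|\lesssim\nu^{K_j}\|\Lambda^j\psi_\lambda\|^{1-1/(4j)} .$$
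So $\|\Lambda^j\psi_\lambda\|$ is bounded by a power of $\nu$ that does not depend on $R$.

Let $Y$ be either $Y_k$ or $i[H,Q']$. The second estimate in (B.3) and Theorem 2 give
$$\big\|\big([Y,V]-\langle[Y,Q']\rangle\big)\psi_\lambda\big\|\lesssim\nu^K\big(R^{-1}+c^{-\theta}\big)=o(1),$$
by our choice of $b$ and $\alpha$. Integrating in $\lambda$, we obtain
$$e^{-i\lambda V}Ye^{i\lambda V}\Omega=\big(Y+i\lambda\langle[Y,Q']\rangle\big)\Omega+o(1)\tag{B.4}$$
in norm, uniformly in $s$ and $k$.

For $Y=i[H,Q']$, equations (B.3) and (B.4) give
$$\frac d{d\lambda}\langle\psi_\lambda|H|\psi_\lambda\rangle=\langle\psi_\lambda|i[H,V]|\psi_\lambda\rangle=2\lambda\langle Q'HQ'\rangle+o(1).$$
Together with (B.1), this is the required bound on the energy.

For $Y=Y_k$, equation (B.4) shows that in the state $U_s\Omega$ the operator $Y_k$ has mean $\mu_k+o(1)$ and a uniformly bounded second moment. Take $B_k=Y_k^{[R_0]}$ with $R_0$ a large constant. By (3.2) and (B.1),
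$$\mathbb E\,s_k\langle U_s^\dagger B_kU_s\rangle=2+o(1)+O(1/R_0)\ge1 .\qquad∎$$
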